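\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\arabic*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newenvironment{numtheorem}[1]{\par\medskip\noindent{\bf Theorem~#1.}\em}{\par\medskip}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
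\newcommand{\cZ}{\mathcal Z}
\newcommand{\sA}{\mathsf A}\newcommand{\sH}{\mathsf H}
\newcommand{\sV}{\mathsf V}\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\ant}{ast}
\DeclareMathOperator{\Tor}{Tor}

\title{Recognizing the $h$-vectors of simplicial balls is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $h$-vectors of simplicial balls have been characterized in dimensions up to $6$. We show that no effective characterization covers all dimensions: there is no algorithm that decides whether a given vector is the $h$-vector of a simplicial ball. This follows from a universality theorem. For every homology sphere $K$ we construct a homology ball whose $h$-vector alone forces $K$, with one facet removed, to occur as a link. We also show that, unlike in the case of spheres, the set of $h$-vectors depends on the notion of ball: it is different for shellable balls, simplicial balls, and homology balls.
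\end{abstract}

\section{Introduction}

A basic question about a class of simplicial complexes is which integer vectors record the face numbers of its members. The question is usually phrased in terms of the $h$-vector, which carries the same information as the $f$-vector and has a direct meaning for the Stanley--Reisner ring.

For spheres the answer is the $g$-theorem, proved for simplicial polytopes by Billera and Lee \cite{BL1} and Stanley \cite{St80}, and for all simplicial spheres in \cite{Adi,APP,KX,PP}. Two features of this answer matter here. It is effective: a vector is tested by checking a few equations and Macaulay's inequalities. It is also insensitive to what is meant by a sphere: boundaries of polytopes, PL spheres, simplicial spheres, and $\Z/2\Z$-homology spheres all have the same $h$-vectors.

The corresponding problem for balls goes back to Billera and Lee \cite{BL2}. They derived necessary conditions from the $g$-theorem and conjectured that these are sufficient, even for polyhedral balls. The conditions do characterize the $h$-vectors of simplicial balls of dimension at most $4$ \cite{Kol,LS}, but Kolins \cite{Kol} showed that they are insufficient from dimension $5$ on. Recently Grisales G\'omez, Murai, and Novik \cite{GMN} found new necessary conditions and used them to settle dimensions $5$ and $6$. They proposed a further necessary condition for higher dimensions, where they note that not even a conjectural characterization is available.

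Our main result shows that no characterization whose conditions can be checked by a computation holds in all dimensions.

\begin{numtheorem}{\ref{thm:main}}
There is no algorithm that decides whether a given integer vector is the $h$-vector of a simplicial ball. The same is true for PL balls.
\end{numtheorem}

The dimension is part of the input. The theorem is not a formal consequence of the fact that balls cannot be recognized, since spheres cannot be recognized either. The difference is that the $h$-vector of a ball can dictate arbitrarily complicated local structure. For a facet $F$ of a complex $K$, write $K\setminus F$ for the complex with $F$ removed.

\begin{numtheorem}{\ref{thm:universal}}
Let $K$ be a $\Z/2\Z$-homology sphere of dimension at least $1$. One can compute from $K$ an integer $d_0$ and, for every $d\ge d_0$, a $\Z/2\Z$-homology $(d-1)$-ball $\Delta_K$ with the following properties.
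\begin{enumerate}
\item If $K$ is a PL sphere, then $\Delta_K$ is a PL ball. If $K$ is a $\Z$-homology sphere, then $\Delta_K$ is a $\Z$-homology ball.
\item Every $\Z/2\Z$-homology ball with the same $h$-vector as $\Delta_K$ has a nonempty face whose link is isomorphic to $K\setminus F$ for some facet $F$ of $K$.
\end{enumerate}
\end{numtheorem}

It follows that the second feature of the $g$-theorem also fails for balls.

\begin{numtheorem}{\ref{thm:classes}}
For every sufficiently large $d$, each of the following exists in dimension $d-1$:
\begin{enumerate}
\item a PL ball whose $h$-vector is not that of any constructible ball, and hence not that of any shellable or polyhedral ball;
\item a $\Z$-homology ball whose $h$-vector is not that of any simplicial ball;
\item a $\Z/2\Z$-homology ball whose $h$-vector is not that of any $\Z$-homology ball.
\end{enumerate}
\end{numtheorem}

The proof of Theorem~\ref{thm:universal} has an algebraic half and a combinatorial half. The $h$-vector of a ball $\Delta$ records two Hilbert functions, one for $\Delta$ and one for $\partial\Delta$. In a degree where both grow maximally, Gotzmann's theorems turn them into two arrangements of linear subspaces. A Lefschetz property from \cite{GMN} implies that the part of the first arrangement lying outside the second cannot disappear as the degree increases. The shrinking arrangement of $\partial\Delta$ can therefore probe one fixed arrangement many times, and the $h$-vector records the outcomes. We design probes whose outcomes determine $K$, and then construct a ball that produces these outcomes.

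The idea of extracting geometry from extremal Hilbert functions is due to Gotzmann \cite{Got} and was developed in \cite{BGM}. Kolins \cite{Kol} used particular $h$-vectors to force a ball to split along a face of codimension one. The computational complexity of sets of $f$-vectors was raised by Nevo \cite{Nevo}. Outside the simplicial setting, Brinkmann and Ziegler \cite{BZ} found $f$-vectors of $3$-spheres that are not $f$-vectors of $4$-polytopes.

Section~\ref{sec:prelim} collects the background. Section~\ref{sec:arr} associates arrangements with a ball. In Section~\ref{sec:force} we define the vectors that encode $K$ and prove that they force a link, and in Section~\ref{sec:construct} we realize such a vector. The three theorems above are deduced in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Simplicial complexes}

A \emph{simplicial complex} $\Omega$ on a finite ground set is a family of subsets, called \emph{faces}, that is closed under taking subsets. Not every element of the ground set needs to be a vertex. We write $\ov F$ for the full simplex on a set $F$, $\partial F$ for its boundary, $*$ for the join, and $\lk$ and $\st$ for links and closed stars. The \emph{antistar} $\ant_\Omega(F)$ consists of the faces that do not contain $F$, and $\Omega-F$ consists of the faces disjoint from $F$. A \emph{ridge} is a face of codimension one. Unions are often written by juxtaposition; thus $Ey$ means $E\cup\{y\}$.

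Once $d$ is fixed, we attach to each finite family $\cS$ of finite sets the power series
\[
H(\cS)=\sum_{\phi\in\cS}\lambda^{|\phi|}(1-\lambda)^{d-|\phi|}.
\]
The coefficient of $\lambda^t$ depends only on the members of $\cS$ of size at most $t$. The \emph{$h$-vector} of a $(d-1)$-dimensional complex $\Delta$ is defined by $H(\Delta)=\sum_{i=0}^d h_i\lambda^i$.

\subsection{Balls and spheres}

A \emph{simplicial ball} is a complex homeomorphic to a ball. A \emph{PL ball} (\emph{PL sphere}) is a complex PL homeomorphic to a simplex (to the boundary of a simplex). Fix a coefficient ring. A $k$-dimensional complex is a \emph{homology $k$-sphere} if the link of each face $\phi$, including $\emptyset$, has the homology of a sphere of dimension $k-|\phi|$. It is a \emph{homology $k$-ball} if each link either has this homology or is acyclic, and the faces with acyclic links form a homology $(k-1)$-sphere. This sphere is the \emph{boundary}, and the other faces are \emph{interior}. Homology balls and spheres are pure and strongly connected, and each ridge lies in at most two facets. The boundary is generated by the ridges that lie in only one.

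Simplicial balls are $\Z$-homology balls, and these are $\Z/2\Z$-homology balls. A homology $(d-1)$-ball $\Delta$ with $h$-vector $h$ satisfies
\begin{equation}\label{eq:DS}
H(\partial\Delta)=(1-\lambda)\sum_i h_i(\partial\Delta)\lambda^i=\sum_{i=0}^d(h_i-h_{d-i})\lambda^i;
\end{equation}
see \cite[Section 3]{Kol}.

We consider three \emph{kinds} of balls and spheres: PL, $\Z$-homology, and $\Z/2\Z$-homology. The following facts are standard. For the PL kind see \cite[Chapters 2 and 3]{RS}. For the other two they follow by applying the K\"unneth formula, the Mayer--Vietoris sequence, and Alexander duality to links.

\begin{lemma}\label{lem:facts}
Fix one of the three kinds. Being a ball or a sphere is invariant under PL homeomorphism, and the following hold.
\begin{enumerate}
\item Links in a sphere are spheres, and links in a ball are balls or spheres. The boundary of a ball is a sphere.
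\item The join of two spheres is a sphere. The join of a ball with a ball or a sphere is a ball.
\item If two $k$-balls lie in a common $k$-ball or $k$-sphere and meet in a $(k-1)$-ball, then their union is a $k$-ball. Each of its interior faces is interior to one of the three given balls.
\item Two $k$-balls that meet exactly in their common boundary form a $k$-sphere.
\item Removing the interior faces of a $k$-ball $\Omega$ from a $k$-sphere that contains it leaves a $k$-ball with boundary $\partial\Omega$. In particular, the antistar of a nonempty face of a sphere is a ball.
\end{enumerate}
\end{lemma}

Let $w$ be an element of the ground set of $\Omega$, and let $w'$ be a new element. The \emph{wedge} of $\Omega$ at $w$ (see \cite{PB}) is the complex
\[
\bigl(\partial\{w,w'\}*(\Omega-w)\bigr)\cup\bigl(\ov{\{w,w'\}}*\lk_\Omega(w)\bigr).
\]
Equivalently, $w$ is replaced by $ww'$ in every minimal nonface. The wedge is the suspension of $\Omega$ if $w$ is not a vertex, and otherwise it becomes the suspension when the edge $ww'$ is subdivided. Hence wedges preserve balls and spheres of each kind. They also preserve the number of elements of the ground set omitted by a facet.

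\subsection{The Stanley--Reisner ring}

For a complex $\Omega$, let $S$ be the polynomial ring over $\C$ with a variable $\xi_i$ for each element $i$ of the ground set. The ideal $I_\Omega$ is generated by the monomials $\xi_\mu=\prod_{i\in\mu}\xi_i$ with $\mu\notin\Omega$, and $\C[\Omega]=S/I_\Omega$. If $\Omega$ is a $\Z/2\Z$-homology ball or sphere of dimension $k-1$, then $k$ generic linear forms are a regular sequence on $\C[\Omega]$, and the quotient has Hilbert function $h(\Omega)$; see \cite[Chapter II]{St96}.

\begin{theorem}[Algebraic $g$-theorem \cite{Adi,APP,PP}, {\cite[Theorem 1.3]{KX}}]\label{thm:g}
Let $\Gamma$ be a $\Z/2\Z$-homology $(k-1)$-sphere, and let $A$ be the quotient of $\C[\Gamma]$ by $k$ generic linear forms. Multiplication by a generic linear form from $A_{i-1}$ to $A_i$ is injective for $i\le\lceil k/2\rceil$ and surjective for all larger $i$.
\end{theorem}

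This supplies the weak Lefschetz hypothesis in the following result.

\begin{theorem}[Murai--Nevo {\cite[Theorem 5.3]{MN}}]\label{thm:MN}
Let $\Gamma$ be a $\Z/2\Z$-homology $(d-1)$-sphere with $h_{k-1}(\Gamma)=h_k(\Gamma)$ for some $1\le k\le d/2$. Then the sets all of whose subsets of size at most $k$ are faces of $\Gamma$ form a homology $d$-ball over $\C$ with boundary $\Gamma$.
\end{theorem}

\subsection{Gotzmann's theorems}

A \emph{Hilbert polynomial} is a polynomial of the form
\[
P(t)=\sum_{i=1}^{\gamma}\binom{t+a_i-i+1}{a_i},\qquad a_1\ge\dots\ge a_\gamma\ge0 .
\]
The Hilbert polynomial of every standard graded algebra has this form. The expression is unique and can be computed from $P$. We call $\gamma(P)=\gamma$ the \emph{Gotzmann number} of $P$; in particular $\gamma(0)=0$. Adding a nonnegative integer to a Hilbert polynomial gives another one. For $t\ge\gamma(P)$, the growth from $P(t)$ to $P(t+1)$ is the largest that Macaulay's theorem allows. Gotzmann's persistence and regularity theorems therefore combine as follows.

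\begin{theorem}[Gotzmann \cite{Got}; see {\cite[Section 4.3]{BH}}]\label{thm:Got}
Let $\fc$ be a homogeneous ideal of a polynomial ring $R$, let $P$ be a Hilbert polynomial, and let $t\ge\max\{1,\gamma(P)\}$. Suppose that $\dim(R/\fc)_i=P(i)$ for $i=t,t+1$. Let $\bar\fc$ be the saturation of the ideal generated by the elements of $\fc$ of degree at most $t$. Then $R/\bar\fc$ has Hilbert polynomial $P$, the ideal $\bar\fc$ is $\gamma(P)$-regular, and $\bar\fc_i=\fc_i$ for $i=t,t+1$.
\end{theorem}

We use two consequences of regularity. The ideal $\bar\fc$ is generated in degrees at most $\gamma(P)$, and every section of $\mathcal O(t)$ on the scheme defined by $\bar\fc$ comes from a form in $R_t$.

\section{The arrangements of a ball}\label{sec:arr}

Throughout this section, $\Delta$ is a $\Z/2\Z$-homology $(d-1)$-ball with $h$-vector $h$ and $n=h_1\ge2$. We take its vertex set to be $[n+d]$. Let $\Theta=(\theta_1,\dots,\theta_d)$ and $\ell$ be generic linear forms in $S$. Then $R=S/(\Theta)$ is a polynomial ring in $n$ variables, in which any $n$ of the forms $\xi_i$ are linearly independent. Let $\fb\subseteq\fa$ be the images in $R$ of $I_\Delta\subseteq I_{\partial\Delta}$. By Theorem~\ref{thm:g} and \eqref{eq:DS},
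\[
\dim(R/\fa)_t=h_t-h_{d-t},\qquad \dim(R/\fb)_t=h_t\qquad\text{for }t\le(d-1)/2.
\]

The next lemma is contained in the proof of \cite[Lemma 3.1]{GMN}. We repeat the argument.

\begin{lemma}\label{lem:lef}
Let $f\in\fa$ be a form with $\deg f+k\le(d-1)/2$. If $\ell^kf\in\fb$, then $f\in\fb$.
\end{lemma}

\begin{proof}
Let $v$ be a new vertex, and consider the sphere $\Gamma=\Delta\cup(\ov v*\partial\Delta)$. Extend $\Theta$ and $\ell$ generically to the new variable, and write $A(\Omega)=\C[\Omega]/(\Theta)$. The exact sequence
\[
0\to\C[\Gamma]\to\C[\Delta]\oplus\C[\ov v*\partial\Delta]\to\C[\partial\Delta]\to0
\]
gives an exact sequence
\[
T\to A(\Gamma)\to A(\Delta)\oplus A(\ov v*\partial\Delta)\to A(\partial\Delta)\to0 .
\]
Here $T$ is a $\Tor_1$ module, and $T_i$ is the kernel of $\theta_d$ on the degree $i-1$ part of $\C[\partial\Delta]/(\theta_1,\dots,\theta_{d-1})$. By Theorem~\ref{thm:g}, $T_i=0$ for $i\le(d-1)/2$.

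Since $f\in\fa$, the pair $(f,0)$ is the image of some $\tilde f\in A(\Gamma)$. The image of $\ell^k\tilde f$ is zero, so $\ell^k\tilde f=0$. Theorem~\ref{thm:g} for $\Gamma$ now gives $\tilde f=0$.
\end{proof}

\begin{definition}
An \emph{arrangement} is a family $\sA$ of subsets of $[n+d]$, each of size less than $n$, that is closed under passing to supersets of size less than $n$. Its \emph{profile} lists the number of its members of each size. We set
\[
\chi_\sA(t)=\sum_{C\in\sA}\binom{t-d-1}{n-1-|C|}.
\]
\end{definition}

Members of different sizes contribute polynomials of different degrees, so $\chi_\sA$ determines the profile. We will often use that two nested arrangements with the same profile are equal.

For a point $z$ of $\operatorname{Proj}R=\mathbb P^{n-1}$, let $C(z)=\{i:\xi_i(z)=0\}$. The sets $C(z)$ are exactly the sets of size less than $n$, and a set of size $n-1$ comes from a single point. A \emph{transversal} of a family of sets is a set that meets each member.

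\begin{lemma}\label{lem:hilb}
Let $\mathcal M$ be a family of subsets of $[n+d]$, let $\fc=(\xi_\mu:\mu\in\mathcal M)\subseteq R$, and let $\sA$ be the arrangement of transversals of $\mathcal M$ of size less than $n$. Then $\fc$ vanishes at $z$ if and only if $C(z)\in\sA$, and $R/\fc$ has Hilbert polynomial $\chi_\sA$.
\end{lemma}

\begin{proof}
The first claim is clear. The module $S/(\xi_\mu:\mu\in\mathcal M)$ has a filtration with quotients $\xi_\phi\,\C[\xi_i:i\in\phi]$, where $\phi$ runs over the complements of all transversals $C$. If $|\phi|\ge d$, then $\Theta$ is a regular sequence on this quotient. If $|\phi|<d$, then all its modules $\Tor^S_i(-,R)$ have finite length. Hence the Hilbert polynomial of $R/\fc$ is the sum of the Hilbert polynomials of these quotients modulo $\Theta$. Only the sets with $|C|<n$ contribute. Each gives a polynomial ring in $n-|C|$ variables, shifted in degree by $n+d-|C|$, whose Hilbert polynomial is $\binom{t-d-1}{n-1-|C|}$.
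\end{proof}

For $t\ge1$, let $\sV(t)$ be the arrangement of transversals of the nonfaces of $\partial\Delta$ of size at most $t$. Define $\sY(t)$ in the same way from the nonfaces of $\Delta$. Then $\sV(t)\subseteq\sY(t)$, and both arrangements shrink as $t$ grows.

\begin{definition}
Let $P$ and $Q$ be Hilbert polynomials. An integer $t\ge\max\{1,\gamma(P),\gamma(Q)\}$ with $2t+3\le d$ is a \emph{checkpoint} of the vector $h$, with polynomials $(P,Q)$, if
\[
h_i-h_{d-i}=P(i)\quad\text{and}\quad h_i=Q(i)\qquad\text{for }i=t,t+1 .
\]
\end{definition}

\begin{lemma}\label{lem:persist}
Let $t\le t'$ be checkpoints of $h$ with polynomials $(P,Q)$ and $(P',Q')$.
\begin{enumerate}
\item We have $\chi_{\sV(t)}=P$, $\chi_{\sY(t)}=Q$, and $\sY(t+1)=\sY(t)$.
\item If $t\ge\gamma(P)+\gamma(Q')$, then $\sY(t)=\sV(t)\cup\sY(t')$.
\item If $P=0$, then every inclusion-minimal member of $\sY(t)$ of size $n-1$ belongs to $\sY(t')$.
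\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar\fa$, $\bar\fb$, and $\bar\fb'$ be the saturated ideals that Theorem~\ref{thm:Got} associates with $(\fa,t)$, $(\fb,t)$, and $(\fb,t')$. By Lemma~\ref{lem:hilb}, their zero sets are described by $\sV(t)$, $\sY(t)$, and $\sY(t')$. Part (1) follows from these two results, the last equality because $\fb_{t+1}=\bar\fb_{t+1}$.

If $f\in\bar\fa\cap\bar\fb'$ has degree $t$, then $f\in\fa$ and $\ell^{t'-t}f\in\bar\fb'_{t'}=\fb_{t'}$. Thus Lemma~\ref{lem:lef} gives
\begin{equation}\label{eq:persist}
(\bar\fa\cap\bar\fb')_t\subseteq\bar\fb .
\end{equation}

For (2), let $C(z)\notin\sV(t)\cup\sY(t')$. Some generator of $\bar\fa$ and some generator of $\bar\fb'$ are nonzero at $z$, and their product has degree at most $t$. A suitable multiple of degree $t$ is still nonzero at $z$, and it lies in $\bar\fb$ by \eqref{eq:persist}. Hence $C(z)\notin\sY(t)$. The other inclusion is clear.

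For (3), such a member is $C(z)$ for an isolated point $z$ of the scheme of $\bar\fb$. Let $Y^\circ$ be the rest of this scheme. By regularity, some $f\in R_t$ vanishes on $Y^\circ$ but not at $z$. If $C(z)\notin\sY(t')$, then the scheme of $\bar\fb'$ is a subscheme of $Y^\circ$, so $f\in\bar\fb'$. Since $\bar\fa=R$, this contradicts \eqref{eq:persist}.
\end{proof}

\section{$h$-vectors that force a link}\label{sec:force}

In this section and the next, $K$ is a fixed $\Z/2\Z$-homology sphere of dimension at least $1$ with vertex set $X=\{x_1,\dots,x_N\}$. Let $\cC$ be the set of complements in $X$ of the facets of $K$. Write $m=|\cC|$, let $c$ be the common size of the members of $\cC$, and fix $C_0\in\cC$. Let $L$ be obtained from $K$ by taking the wedge at each $x_a$, with new vertices $X'=\{x_1',\dots,x_N'\}$. Let $p$ be the number of faces of $L$ that are not contained in $X$. Set
\[
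n=c+p+4,\qquad e=2^{N+1}-1,\qquad r_a=2^{N+1-a}(N+1)^2\ \ (0\le a\le N),\qquad r=r_0 .
\]
We use the set of symbols
\[
\cN=\{x_0,\dots,x_N\}\cup\{u_1,\dots,u_p\}\cup\{y_1,\dots,y_{r+1}\}\cup\{z_1,\dots,z_e\}
\]
and its subsets
\[
X^+=\{x_0,\dots,x_N\},\qquad \eta=\{y_1,\dots,y_r\},\qquad E=\{z_1,x_0,u_1,\dots,u_p\}.
\]
List the nonempty subsets of $X^+$ as $W_1,\dots,W_e$, with $W_1=\{x_0\}$.

A \emph{pattern} is a family of subsets of $\cN$ that is closed under supersets. We specify patterns by generators:
\begin{align*}
\cX&=\langle\, x_ay_j\ (0\le a\le N,\ 1\le j\le r_a),\ \ x_0u_1\cdots u_p\,y_{r+1}C\ (C\in\cC)\,\rangle,\\
\cZ_i&=\langle\, z_1,\dots,z_i\,\rangle,\\
\cZ_i'&=\langle\, z_1,\dots,z_{i-1},\ \ z_ix\ (x\in W_i)\,\rangle,\\
\cE_k&=\langle\, z_1x_0u_1\cdots u_k\,\rangle,\\
\cY&=\langle\, Ey_1,\dots,Ey_{r+1}\,\rangle,\\
\cK&=\langle\, Ey_1,\dots,Ey_r,\ \ Ey_{r+1}C\ (C\in\cC)\,\rangle,\\
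\cK'&=\langle\, Ey_1,\dots,Ey_r,\ \ Ey_{r+1}C_0\,\rangle .
\end{align*}
Apart from $\cX$, they form a chain
\[
\cZ_e\supset\cZ_e'\supset\cZ_{e-1}\supset\dots\supset\cZ_1\supset\cZ_1'\supset\cE_1\supset\dots\supset\cE_p\supset\cY\supset\cK\supset\cK',
\]
whose terms we denote by $\cV_1,\dots,\cV_{s+1}$. Thus $\cV_s=\cK$. Note that $\cX\cap\cE_p=\cK$, and that each set $Ey_{r+1}C$ has size $n-1$.

The pattern $\cX$ is the object to be probed. Its two-element generators form a graph in which each $x_a$ can be recognized by its degree, and its other generators list the facets of $K$. The step from $\cZ_i$ to $\cZ_i'$ is a probe that counts the members of $\cX$ disjoint from $W_i$.

On a set of size $n+d$ containing $\cN$, a pattern $\cP$ defines the arrangement $[\cP]$ of all $C$ with $|C|<n$ and $C\cap\cN\in\cP$. We refer to these arrangements as \emph{the model}. By the Vandermonde identity, $\chi_{[\cP]}$ equals
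\[
\chi_\cP(t)=\sum_{C\in\cP,\ |C|<n}\binom{t+n-1-|\cN|}{n-1-|C|},
\]
which does not depend on $d$. It is a Hilbert polynomial, by Lemma~\ref{lem:hilb} applied to the family of transversals of $\cP$.

\begin{definition}\label{def:code}
A vector $h=(h_0,\dots,h_d)$ is a \emph{code for $K$} if $h_1=n$ and, for some integers $\alpha,\beta\ge0$, it has checkpoints $t_1<\dots<t_{s+5}$ with the polynomials
\[
\begin{array}{c|ccccc}
j&1\le j\le s&s+1&s+2,\ s+3&s+4&s+5\\\hline
P_j&\chi_{\cV_j}&\chi_\cK&\chi_{\cK'}&0&0\\
Q_j&\chi_{\cV_j\cup\cX}&\chi_\cK+\alpha&\chi_\cK+\alpha&\chi_\cK+\alpha&\beta
\end{array}
\]
such that
\begin{equation}\label{eq:times}
t_1\ge\max_{j\le s}\gamma(P_j)+\gamma(Q_s),\qquad t_{s+3}\ge|\cN|+n\bigl(m+\alpha+t_{s+2}^{\,n}\bigr).
\end{equation}
\end{definition}

For the rest of this section, let $\Delta$ be a $\Z/2\Z$-homology ball whose $h$-vector is a code for $K$. Write $\sV_j=\sV(t_j)$ and $\sY_j=\sY(t_j)$. The first $s$ checkpoints recover $K$.

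\begin{lemma}\label{lem:decode}
The elements of $E\cup X\cup\{y_1,\dots,y_{r+1}\}$ can be identified with distinct vertices of $\Delta$ in such a way that $\sV_s=[\cK]$.
\end{lemma}

\begin{proof}
We name vertices of $\Delta$ as the proof proceeds. Call a count or a profile \emph{correct} if it agrees with the corresponding one in the model. By Lemma~\ref{lem:persist}(1), $\sV_j$ and $\sY_j$ have the profiles of $[\cV_j]$ and $[\cV_j\cup\cX]$ for $j\le s$. We write $\sV[\cP]$ for $\sV_j$ when $\cP=\cV_j$.

\smallskip\noindent\emph{Step 1: the probes.}
The arrangement $\sV[\cZ_e]$ has $e$ singletons. They generate an arrangement with the correct profile, so they generate $\sV[\cZ_e]$.

Suppose that $\sV[\cZ_i]$ is generated by $i$ singletons. Its subarrangement $\sV[\cZ_i']$ retains $i-1$ of them; name the lost one $z_i$. The profile shows that $\sV[\cZ_i']$ has exactly $|W_i|$ pairs avoiding the retained singletons. These pairs lie in $\sV[\cZ_i]$, so they are the pairs $z_iw$, where $w$ runs over a set $W_i'$ of size $|W_i|$. The singletons and these pairs generate an arrangement with the correct profile, so they generate $\sV[\cZ_i']$. For $i>1$, the retained singletons generate $\sV[\cZ_{i-1}]$ for the same reason.

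Likewise, $\sV[\cE_p]$ is generated by one set $E'\supseteq z_1W_1'$ of size $p+2$, and $\sV[\cY]$ is generated by $r+1$ sets of the form $E'y$.

\smallskip\noindent\emph{Step 2: the probed arrangement.}
Set $\sX=\sY_s$. By \eqref{eq:times} and Lemma~\ref{lem:persist}(2), $\sY_j=\sV_j\cup\sX$ for all $j\le s$. Hence $\sX$, $\sX\setminus\sV_j$, and $\sX\cap\sV_j$ have correct profiles, with $\sX$ corresponding to $[\cX]$.

Let $Z_0=\{z_1,\dots,z_e\}$, and let $\sX_0=\sX\setminus\sV_1$ be the family of members of $\sX$ that avoid $Z_0$. The arrangement $\{C:|C|<n,\ C\setminus Z_0\in\sX_0\}$ is contained in $\sX$, and its profile is determined by that of $\sX_0$. In the model it is all of $[\cX]$. Therefore, for $|C|<n$,
\begin{equation}\label{eq:cone}
C\in\sX\iff C\setminus Z_0\in\sX_0 .
\end{equation}

Consider the members of $\sX$ that lie in $\sV[\cZ_i]$ but not in $\sV[\cZ_i']$. They contain $z_i$ and avoid $z_1,\dots,z_{i-1}$ and $W_i'$. Their number in each size is correct.

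\smallskip\noindent\emph{Step 3: the vertices $x_a$.}
The family $\sX_0$ has no members of size less than two, and its members of size two form a graph with $\sum_a r_a$ edges. By \eqref{eq:cone}, the sets of size three counted at the end of Step 2 correspond to the edges that avoid $W_i'$. Hence $W_i'$ meets exactly $\sum_{x_a\in W_i}r_a$ edges.

Taking $W_i=\{x_a\}$ gives a vertex of degree $r_a$, which we name $x_a$. Taking $W_i=X^+$ gives a set of $N+1$ vertices that meets every edge. Vertices outside this set have degree at most $N+1<r_N$, so the set is $X^+$. The degrees of the $x_a$ add up to the number of edges, so no edge joins two of them.

For arbitrary $i$, the set $W_i'$ therefore meets $\sum_{x_a\in W_i'}r_a+\varepsilon$ edges, where $0\le\varepsilon\le(N+1)^2$. The numbers $r_a$ are $2(N+1)^2$ times distinct powers of two. It follows that $W_i'\cap X^+=W_i$, and hence $W_i'=W_i$.

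Name the neighbors of $x_0$ in the graph $y_1,\dots,y_r$. They form a set $\eta$ disjoint from $X^+\cup Z_0$.

\smallskip\noindent\emph{Step 4: the facets of $K$.}
By \eqref{eq:cone}, the sets counted at the end of Step 2 are the sets $Gz_iZ'$ of size less than $n$, where $G\in\sX_0$ avoids $W_i$ and $Z'\subseteq\{z_{i+1},\dots,z_e\}$. By induction on $k$, the number of $G\in\sX_0$ of size $k$ that avoid $W_i$ is correct for every $k\le n-2$. By inclusion--exclusion, so is the number of $G\in\sX_0$ of size $k$ with $G\cap X^+=A$, for every $A\subseteq X^+$.

Suppose that $x_0\in A$. Every set of size $k$ that avoids $Z_0$, meets $\eta$, and intersects $X^+$ in $A$ belongs to $\sX_0$, just as in the model. Subtracting these sets and comparing with the generators of $\cX$, we obtain the following.
\begin{itemize}
\item[$(*)$] Exactly $m$ members of $\sX_0$ have size at most $n-2$, contain $x_0$, and avoid $\eta$. They all have size $n-2$, and they can be indexed as $G_C$, $C\in\cC$, so that $G_C\cap X=C$.
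\end{itemize}

\smallskip\noindent\emph{Step 5: conclusion.}
We have $\sV_s\subseteq\sX\cap\sV[\cE_p]$, and the two sides have the same profile because $\cX\cap\cE_p=\cK$. So they are equal. The profile of $\sV_s$ then shows that $E'\notin\sX$. Since $x_0\in E'$, the set $E'$ avoids $\eta$, and $E'y_1,\dots,E'y_r$ lie in $\sV_s$. These are $r$ of the generators of $\sV[\cY]$; name the remaining one $E'y_{r+1}$.

By its profile, $\sV_s$ has exactly $m$ members that avoid $\eta$, all of size $n-1$. They contain $E'y_{r+1}$, since $\sV_s\subseteq\sV[\cY]$. In particular they contain $x_0$ and $z_1$. By \eqref{eq:cone} and $(*)$, they are the sets $G_Cz_1$ for $C\in\cC$. No vertex of $K$ lies in every $C\in\cC$, so $E'y_{r+1}$ is disjoint from $X$. Comparing sizes gives $G_Cz_1=E'y_{r+1}C$. It remains to identify $E$ with $E'$.
\end{proof}

The last five checkpoints turn this copy of $K$ into a link.

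\begin{proposition}\label{prop:force}
The ball $\Delta$ has a nonempty face whose link is isomorphic to $K\setminus F$ for some facet $F$ of $K$.
\end{proposition}

\begin{proof}
We use the names from Lemma~\ref{lem:decode}. Let $\sH$ be the arrangement generated by $Ey_1,\dots,Ey_r$, and set $T_C=Ey_{r+1}C$. Then $\sV_s=\sH\cup\{T_C:C\in\cC\}$. The arrangements $\sV_j$ and $\sY_j$ shrink as $j$ grows, and their profiles are given by Definition~\ref{def:code}. This has three consequences.
\begin{itemize}
\item We have $\sV_{s+1}=\sV_s$. Moreover, $\sY_{s+1}=\dots=\sY_{s+4}$ consists of $\sV_s$ and $\alpha$ further sets of size $n-1$.
\item The arrangement $\sV_{s+2}=\sV_{s+3}$ retains all members of $\sV_s$ of size less than $n-1$. So it equals $\sH\cup\{T_{C_1}\}$ for some $C_1\in\cC$.
\item Each $T_C$ is a minimal member of $\sY_{s+4}$. By Lemma~\ref{lem:persist}(3) and (1), it belongs to $\sY(t_{s+5}+1)$.
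\end{itemize}
Let $\sigma=[n+d]\setminus(Ey_{r+1}X)$, $F_1=X\setminus C_1$, and $\tau=\sigma F_1$. Note that $\eta\subseteq\sigma$ and that $\tau$ is the complement of $T_{C_1}$.

Let $\Gamma=\Delta\cup(\ov v*\partial\Delta)$ and $k=t_{s+5}+1$. Since $h_i(\Gamma)=h_i+h_{i-1}(\partial\Delta)$, equation \eqref{eq:DS} and the last checkpoint give
\[
h_k(\Gamma)-h_{k-1}(\Gamma)=(h_k-h_{k-1})+(h_{k-1}-h_{d-k+1})=0 .
\]
Let $\Omega$ be the homology $d$-ball with boundary $\Gamma$ given by Theorem~\ref{thm:MN}. Since $T_C\in\sY(k)$ for all $C$, the set $\sigma F$ is a facet of $\Omega$ for every facet $F$ of $K$. The link of $\sigma$ in $\Omega$ is a homology ball or sphere of the same dimension as $K$, and it contains $K$. It is strongly connected and has at most two facets on each ridge, so $\lk_\Omega(\sigma)=K$.

We now examine the facets $\phi$ of $\Omega$ that contain $\eta$. Write $\phi^c=[n+d]\setminus\phi$. Call such a facet \emph{regular} if $v\in\phi$ and $T_{C_1}\subseteq\phi^c$, and \emph{exceptional} otherwise.

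If $v\notin\phi$, then $\phi^c$ is a member of $\sY_{s+1}$ that avoids $\eta$. There are at most $m+\alpha$ such facets. If $v\in\phi$, then $\phi^c$ has size $n$ and is a transversal of the nonfaces of $\partial\Delta$ of size at most $t_{s+2}$. If it is not a minimal transversal, then it contains a member of $\sV_{s+2}$ that avoids $\eta$, so $\phi$ is regular. A family of sets of size at most $t$ has at most $t^n$ minimal transversals of size $n$, since each is obtained by choosing, $n$ times, an element of the first set not yet met. Hence there are at most $m+\alpha+t_{s+2}^{\,n}$ exceptional facets.

Let $\rho\subseteq\tau$ consist of $\eta$, $F_1$, and all elements of $\tau$ that are omitted by some exceptional facet. By \eqref{eq:times}, $|\rho|\le t_{s+3}$. Since $\rho$ is disjoint from $T_{C_1}\in\sV_{s+3}$, it is a face of $\partial\Delta$. So some facet $\phi_0$ of $\Omega$ contains $\rho v$. The set $\phi_0^c$ has $n$ elements, so it meets $\tau$. If $\phi_0$ were exceptional, then $\phi_0^c$ would meet $\rho$, which is absurd. Therefore $\phi_0$ is regular, and $\phi_0^c=T_{C_1}w$ for some $w\in\tau\setminus\rho\subseteq\sigma\setminus\eta$.

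The vertex $w$ lies in every exceptional facet and in every regular facet other than $\phi_0$. Consequently, the facets of $\Omega$ that contain $\sigma'=\sigma\setminus\{w\}$ are $\phi_0=\sigma'F_1v$ and the sets $\sigma F$, where $F$ is a facet of $K$. The facets of $\Delta$ are the ridges of $\Omega$ that avoid $v$ and lie in only one facet of $\Omega$. Those containing $\sigma'$ are thus the sets $\sigma'F$ with $F\ne F_1$. Hence $\lk_\Delta(\sigma')=K\setminus F_1$.
\end{proof}

\section{A ball whose $h$-vector is a code}\label{sec:construct}

In this section, the words ball and sphere refer to any one of the three kinds for which $K$ is a sphere. The construction itself does not depend on the kind. For a complex $\Omega$ and a pattern $\cP$, set
\[
\Omega_\cP=\{\phi\in\Omega:\cN\setminus\phi\in\cP\}.
\]
We first build a sphere $\Sigma$ in which all the relevant patterns cut out balls. We then use wedges to control the degrees in which the pieces of these balls affect the $h$-vector. This second step resembles the use of polarization in \cite{Mur}.

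Start with the suspension $\partial\{x_0,x_0'\}*L$. For each face $\phi$ of $L$ not contained in $X$, in order of decreasing size, perform a stellar subdivision at $x_0\phi$ with new vertex $u_\phi$. Call the resulting sphere $\Sigma^0$, and number the new vertices $u_p,\dots,u_1$ in order of creation. The faces of $\Sigma^0$ containing $x_0$ are the sets
\begin{equation}\label{eq:faces}
x_0\,G\,u_{\phi_1}\cdots u_{\phi_k},\qquad k\ge0,\quad G\subseteq X,\quad \phi_1\subsetneq\dots\subsetneq\phi_k,\quad G\subseteq\phi_1\text{ if }k>0 .
\end{equation}
Moreover, every face containing $u_\phi$ meets $X$ in a subset of $\phi$.

Let $\Sigma^1$ be obtained from $\Sigma^0$ by taking the wedge at each $u_k$, with new vertices $U'=\{u_1',\dots,u_p'\}$. Finally, put $Y=\{y_1,\dots,y_{r+1},y'\}$ and $Z=\{z_1,\dots,z_e,z'\}$, and let
\[
\Sigma^2=\Sigma^1*\partial Y,\qquad\Sigma=\Sigma^2*\partial Z .
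\]
The vertex set of the sphere $\Sigma$ is the union of $\cN$ and the set $\cA$ of primed vertices. The set $\cN$ is a face of $\Sigma$, and each facet omits $c+1+p+2=n-1$ vertices. We call a ball in a sphere \emph{full} if the two have the same dimension.

\begin{lemma}\label{lem:sigma1}
The following are full balls in $\Sigma^1$:
\begin{enumerate}
\item $\ant(W)\cap\ant(W')$, for nonempty sets $W,W'\subseteq X^+$ with $x_0\in W'$;
\item $\Sigma^1-x_0u_1\cdots u_k$, for $0\le k\le p$. For $k=p$ this ball is $L*\ov{x_0'U'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we may work in $\Sigma^0$, since the wedges at the $u_k$ commute with these antistars. If $W$ and $W'$ are nested, apply Lemma~\ref{lem:facts}(5). Assume that they are not.

We first check that $\st(W)\cap\st(W')=\st(W\cup W')$. Suppose that $\psi W$ and $\psi W'$ are faces. Then $\psi W'$ has the form \eqref{eq:faces}. If $k>0$, then $u_{\phi_1}\in\psi$, so $W\cap X\subseteq\phi_1$. In either case $\psi WW'$ has the form \eqref{eq:faces}, as claimed.

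Now pass to the link of $O=W\cap W'$, and put $A=W\setminus O$ and $A'=W'\setminus O$. The antistar $G$ of $A$ in $\lk(A')$ is a ball with boundary $\partial A*\lk(AA')$. We have
\[
\st(A)\cup\st(A')=\st(A)\cup(\ov{A'}*G),\qquad \st(A)\cap(\ov{A'}*G)=\ov{A'}*\partial G,
\]
where the second equality uses the claim. By Lemma~\ref{lem:facts}(3), $\st(A)\cup\st(A')$ is a ball, and each of its interior faces contains $A$ or $A'$. Conversely, a face containing $A$ or $A'$ has its whole star in this ball and so is interior. Joining with $\ov O$ gives a full ball in $\Sigma^0$ whose interior faces are exactly the faces containing $W$ or $W'$. Now apply Lemma~\ref{lem:facts}(5).

For (2), note that $\Sigma^0-x_0u_1\cdots u_k$ is the antistar of $x_0$ in the sphere that we had before the last $k$ subdivisions. The complex in (2) is obtained from this ball by wedges at $u_{k+1},\dots,u_p$ and a join with the simplex on $u_1',\dots,u_k'$.
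\end{proof}

\begin{lemma}\label{lem:chain}
Let $\Omega_1\supseteq\dots\supseteq\Omega_k$ be balls or spheres of the same dimension, and let $V$ be a set of new vertices that properly contains $\{v_1,\dots,v_k\}$. Then $\bigcup_{j}\Omega_j*\ov{V\setminus v_j}$ is a ball of the same dimension as $\Omega_1*\partial V$.
\end{lemma}

\begin{proof}
Each term is a ball in $\Omega_1*\partial V$. For $j>1$, the $j$th term meets the union of the earlier ones in $\Omega_j*\partial\{v_1,\dots,v_{j-1}\}*\ov{V\setminus\{v_1,\dots,v_j\}}$, which is a ball of dimension one less. Apply Lemma~\ref{lem:facts}(3).
\end{proof}

For full balls $\Omega'\subseteq\Omega$ in $\Sigma$, we say that $\Omega$ \emph{extends} $\Omega'$ if either $\Omega=\Omega'$, or $\Omega=\Omega'\cup Q$ for a full ball $Q$ such that $Q\cap\Omega'$ is a ball or sphere of dimension one less. We consider the two chains of patterns
\begin{equation}\label{eq:chains}
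\cV_1\supseteq\dots\supseteq\cV_{s+1}\qquad\text{and}\qquad\cX\supseteq\cX\cap\cV_1\supseteq\dots\supseteq\cX\cap\cV_{s+1}.
\end{equation}

\begin{lemma}\label{lem:extend}
For each pattern $\cP$ in \eqref{eq:chains}, the complex $\Sigma_\cP$ is a full ball in $\Sigma$. If $\cP'$ is the next pattern in the same chain, then $\Sigma_\cP$ extends $\Sigma_{\cP'}$.
\end{lemma}

\begin{proof}
We have $\Sigma^2_\cX=\bigcup_{j=1}^{r+1}\Omega_j*\ov{Y\setminus y_j}$, where
\[
\Omega_j=\ant_{\Sigma^1}(\{x_a:r_a\ge j\})\quad(j\le r),\qquad\Omega_{r+1}=K*\ov{X'x_0'U'} .
\]
These are nested full balls in $\Sigma^1$. They remain so when we take the antistar of a nonempty set $W\subseteq X^+$, and when we delete $x_0,u_1,\dots,u_k$. For $j\le r$ this is Lemma~\ref{lem:sigma1}. For $j=r+1$, the only possible change is that $K$ is replaced by the ball $\ant_K(W)$.

Let $\Psi$ be $\Sigma^2$ for the first chain and $\Sigma^2_\cX$ for the second. By the above and Lemma~\ref{lem:chain}, the complexes $\Sigma^2_\cX$, $\ant_\Psi(W)$, and $\Psi-x_0u_1\cdots u_k$ are full balls in $\Sigma^2$. Thus $\Sigma_\cX=\Sigma^2_\cX*\partial Z$ is a full ball. In either chain, the terms belonging to $\cZ_i$, $\cZ_i'$, and $\cE_k$ cut out, respectively,
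\begin{gather*}
\bigcup_{l\le i}\Psi*\ov{Z\setminus z_l},\qquad
\Bigl(\bigcup_{l<i}\Psi*\ov{Z\setminus z_l}\Bigr)\cup\Bigl(\ant_\Psi(W_i)*\ov{Z\setminus z_i}\Bigr),\\
(\Psi-x_0u_1\cdots u_k)*\ov{Z\setminus z_1}.
\end{gather*}
These are full balls by Lemma~\ref{lem:chain}.

The remaining patterns in \eqref{eq:chains} are $\cY$, $\cK$, and $\cK'$. Put $\kappa=x_0'U'\cup(Z\setminus z_1)$ and $F_0=X\setminus C_0$. These three patterns cut out
\[
\ov\kappa*\Bigl(\bigcup_{j\le r}L*\ov{Y\setminus y_j}\ \cup\ L^\circ*\ov{Y\setminus y_{r+1}}\Bigr)
\]
with $L^\circ=L$, $K*\ov{X'}$, and $\ov{F_0X'}$, respectively. Lemma~\ref{lem:chain} applies again.

We turn to the second claim. In every nontrivial step other than $\cY\supset\cK$ and $\cK\supset\cK'$, the complex $\Sigma_{\cP'}$ is the antistar in $\Sigma_\cP$ of a nonempty face $F$. Indeed, $F$ is one of $z_1\cdots z_i$, $z_1\cdots z_{i-1}W_i$, $\{u_k\}$, and $y_1\cdots y_{r+1}$. We take $Q=\ov F*\lk(F)$, with the link taken in $\Sigma_\cP$. It meets $\Sigma_{\cP'}$ in $\partial F*\lk(F)$.

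For $\cY\supset\cK$, let $G$ be the ball obtained from $L$ by removing the interior faces of $K*\ov{X'}$, and take $Q=\ov{\kappa y'}*G*\ov\eta$. A face of $Q$ lies in $\Sigma_\cK$ exactly when it omits an element of $\eta$ or its part in $G$ lies in $\partial G$. So $Q\cap\Sigma_\cK=\ov{\kappa y'}*\partial(G*\ov\eta)$ is a ball. For $\cK\supset\cK'$, argue in the same way with $G=K\setminus F_0$ and with $\kappa X'$ in place of $\kappa$.
\end{proof}

Let $o$ be a new element and $\cA^+=\cA\cup\{o\}$. We regard $\Sigma$ and $\widehat\Sigma=\ov o*\Sigma$ as complexes on the ground set $\cN\cup\cA^+$. Their facets omit $n$ and $n-1$ elements, respectively. Given a positive integer $M$ and a nonempty set $\cF$, consider the ground set
\[
\cU=\cN\sqcup(\cA^+\times[M])\sqcup\cF,\qquad d=|\cU|-n .
\]
For a complex $\Omega$ on $\cN\cup\cA^+$ and $1\le J\le M$, let $\Omega[J]$ consist of the sets $\phi\subseteq\cU$ such that
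\[
(\phi\cap\cN)\cup\bigl\{w\in\cA^+:\{w\}\times[J]\subseteq\phi\bigr\}\in\Omega .
\]
This complex arises from $\Omega$ by wedges and by coning over the elements of $\cF$ and the pairs $(w,i)$ with $i>J$. So if $\Omega$ is a ball or a sphere, then $\Omega[J]$ is a ball whose facets omit the same number of elements. The operation commutes with unions, with intersections, and with $\Omega\mapsto\Omega_\cP$. Also, $\Omega[J]\subseteq\Omega[J']$ for $J\le J'$.

\begin{lemma}\label{lem:stair}
Let $\cP_1\supseteq\dots\supseteq\cP_k$ be consecutive terms of one of the chains \eqref{eq:chains}, and let $1\le J_1\le\dots\le J_k\le M$. Then $\bigcup_i\Sigma_{\cP_i}[J_i]$ is a $(d-1)$-ball, and $\bigcup_i\widehat\Sigma_{\cP_i}[J_i]$ is a $d$-ball.
\end{lemma}

\begin{proof}
We use induction on $k$. Let $B'$ be the union of the terms with $i>1$, and suppose that $\Sigma_{\cP_1}=\Sigma_{\cP_2}\cup Q$ as in Lemma~\ref{lem:extend}. Since $\Sigma_{\cP_2}[J_1]\subseteq B'$, the whole union is $B'\cup Q[J_1]$. Every face $\phi\in B'$ satisfies $\cN\setminus\phi\in\cP_2$. Hence $B'\cap Q[J_1]=(Q\cap\Sigma_{\cP_2})[J_1]$, which is a $(d-2)$-ball. Now apply Lemma~\ref{lem:facts}(3) inside $\Sigma[M]$. For $\widehat\Sigma$, replace $Q$ by $\ov o*Q$.
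\end{proof}

\begin{proposition}\label{prop:construct}
One can compute from $K$ an integer $d_0$ and, for every $d\ge d_0$, a $(d-1)$-ball whose $h$-vector is a code for $K$.
\end{proposition}

\begin{proof}
For integers $J_1<\dots<J_{s+4}=M$, to be chosen below, define
\begin{align*}
B&=\bigcup_{j<s}\Sigma_{\cV_j}[J_j]\ \cup\ \Sigma_\cK[J_{s+1}]\ \cup\ \Sigma_{\cK'}[J_{s+3}],\\
D&=\widehat\Sigma_\cX[J_s]\ \cup\ \widehat\Sigma_\cK[J_{s+4}].
\end{align*}
Let $\alpha$ be the number of facets $\phi$ of $\widehat\Sigma_\cX[J_s]$ with $\cN\setminus\phi\notin\cK$, and let $\beta$ be the number of facets of $D$. Then $\alpha$ depends only on $J_s$, and $\beta$ depends only on $J_s$ and $J_{s+4}$.

Write $b(J)=|\cN|+|\cA^+|J$ and $J_0=0$. For $j=1,\dots,s+5$ in turn, let $t_j$ be the least integer that exceeds $b(J_{j-1})$, $\gamma(P_j)$, and $\gamma(Q_j)$ and obeys \eqref{eq:times}, and put $J_j=t_j+2$. Here $P_j$ and $Q_j$ are as in Definition~\ref{def:code}; they depend only on earlier choices. Set $d_0=2t_{s+5}+3$. For $d\ge d_0$, choose $\cF$ so that $|\cU|=n+d$. Then $|\cF|>t_{s+5}+1$.

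\smallskip\noindent\emph{The ball.}
By Lemma~\ref{lem:stair}, $B$ is a $(d-1)$-ball. So is $B_\cX$, by the same lemma for the second chain. Also, $D$ is a $d$-ball: use the second chain from $\cX$ to $\cK$, with the value $J_s$ at all terms but the last.

We claim that $B\cap D=B_\cX$. Clearly $B\cap D\subseteq B_\cX$. A face $\phi\in B_\cX$ lies in $\Sigma_\cK[J_{s+3}]$ if $\cN\setminus\phi\in\cK$, and in $\Sigma_\cX[J_{s-1}]$ otherwise. Both complexes are contained in $D$, which proves the claim. Each face of $B$ omits some pair $(o,i)$, and $D$ is a cone over each such pair. So $B_\cX\subseteq\partial D$.

The spheres $B\cup(\ov v*\partial B)$ and $\partial D$ thus meet exactly in the full ball $B_\cX$. Remove the interior faces of $B_\cX$ from their union. By Lemma~\ref{lem:facts}(5) and (4), the result is a sphere. The antistar of $v$ in this sphere is the ball
\[
\Delta=(B\cup\partial D)\setminus\{\text{interior faces of }B_\cX\},\qquad\text{with }\partial\Delta=\partial B .
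\]
The balls $B$, $D$, and $B_\cX$ are cones over each element of $\cF$, so their interior faces contain $\cF$. Hence, in sizes at most $t_{s+5}+1$, the faces of $\partial\Delta$ are those of $B$, and the faces of $\Delta$ are those of $B\cup D$. Every element of $\cU$ is a vertex of $\Sigma_{\cV_1}[J_1]$, so $h_1(\Delta)=n$.

\smallskip\noindent\emph{The checkpoints.}
Let $t\in\{t_j,t_j+1\}$, so that $b(J_{j-1})<t<J_j$. By \eqref{eq:DS}, we must show that the coefficient of $\lambda^t$ is $P_j(t)$ in $H(B)$ and $Q_j(t)$ in $H(B\cup D)$. We use two observations.
\begin{enumerate}[label=(\alph*)]
\item If a complex contains $\Sigma_\cP[J_j]$, then its faces $\phi$ with $\cN\setminus\phi\in\cP$ contribute $\chi_\cP(t)$. Indeed, since $\cN\in\Sigma$, every set $\phi\subseteq\cU$ with $|\phi|<J_j$ and $\cN\setminus\phi\in\cP$ is a face. So the contribution is the coefficient of $\lambda^t$ in $\sum_{C\in\cP}\lambda^{|\cN|-|C|}(1-\lambda)^{|C|-n}$, which is $\chi_\cP(t)$ because $t>|\cN|$.
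\item Let $\cS$ be a family of subsets of $\cU$ of size at most $d+1$, such that membership of $\phi$ in $\cS$ depends only on the part $\psi$ of $\phi$ in $\cN\cup(\cA^+\times[J_{j-1}])$. Then $\cS$ contributes the number of its members of size $d+1$. Indeed, with $b=b(J_{j-1})$ we have $H(\cS)=\sum_\psi\lambda^{|\psi|}(1-\lambda)^{b-n-|\psi|}$, where $|\psi|\le b-n+1$. Each term is a polynomial of degree $b-n$, except that each member of size $d+1$ gives a term $\lambda^{b-n+1}/(1-\lambda)$.
\end{enumerate}

For $B$, apply (a) with $\cP=\cV_j$ if $j\le s$, with $\cP=\cK$ if $j=s+1$, with $\cP=\cK'$ if $j\in\{s+2,s+3\}$, and with the empty pattern if $j\ge s+4$. In each case the other faces come from terms of $B$ with parameter at most $J_{j-1}$. They contribute $0$ by (b), so the total is $P_j(t)$.

For $B\cup D$, apply (a) with $\cP=\cV_j\cup\cX$ if $j\le s$, with $\cP=\cK$ if $s<j\le s+4$, and with the empty pattern if $j=s+5$. Again (b) applies to the other faces, and in these three cases they contribute $0$, $\alpha$, and $\beta$. The total is $Q_j(t)$.
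\end{proof}

\section{Undecidability; different classes of balls}\label{sec:main}

Propositions~\ref{prop:force} and~\ref{prop:construct} together give the universality theorem.

\begin{theorem}\label{thm:universal}
Let $K$ be a $\Z/2\Z$-homology sphere of dimension at least $1$. One can compute from $K$ an integer $d_0$ and, for every $d\ge d_0$, a $\Z/2\Z$-homology $(d-1)$-ball $\Delta_K$ with the following properties.
\begin{enumerate}
\item If $K$ is a PL sphere, then $\Delta_K$ is a PL ball. If $K$ is a $\Z$-homology sphere, then $\Delta_K$ is a $\Z$-homology ball.
\item Every $\Z/2\Z$-homology ball with the same $h$-vector as $\Delta_K$ has a nonempty face whose link is isomorphic to $K\setminus F$ for some facet $F$ of $K$.
\end{enumerate}
\end{theorem}

Applying the theorem to the suspension of $K$ forces $K$ itself to be a link, since the removed facet misses one of the two suspension vertices. For simplicial balls, however, it is the missing facet that matters. By the double suspension theorem, interior links of a simplicial ball need not be simply connected. Boundary links are more restricted. The following observation is classical in spirit; compare \cite{Gla}.

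\begin{lemma}\label{lem:pi1}
Let $K$ be a closed connected combinatorial manifold of dimension at least $3$, and let $F$ be a facet of $K$. If $K\setminus F$ is the link of a nonempty face $\rho$ in a simplicial ball $\Delta$, then $K$ is simply connected.
\end{lemma}

\begin{proof}
The boundary of the manifold $|\Delta|$ is $|\partial\Delta|$, as both are detected by local homology. The link of $\rho$ in $\partial\Delta$ is $\partial F$. A point $z$ in the relative interior of $\rho$ therefore has a nested basis of neighborhoods $U$, each the product of an open ball and an open cone over $|K\setminus F|$. The set $U\setminus|\partial\Delta|$ is the product of an open ball, an open interval, and $|K|\setminus|\ov F|$. The inclusions between these sets are homotopy equivalences.

Since $z$ is a boundary point of a manifold, some half-ball neighborhood $U_1$ of $z$ lies between two of the sets $U$, and $U_1\setminus|\partial\Delta|$ is contractible. So $|K|\setminus|\ov F|$ is simply connected. Removing a PL ball does not change the fundamental group of a PL manifold of dimension at least $3$.
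\end{proof}

By a theorem of Novikov, no algorithm decides whether a given closed connected combinatorial $6$-manifold is a PL sphere; see \cite{VKF,CL} and \cite[Theorem 1.6]{FHK}. We can now prove our main result.

\begin{theorem}\label{thm:main}
There is no algorithm that decides whether a given integer vector is the $h$-vector of a simplicial ball. The same is true for PL balls.
\end{theorem}

\begin{proof}
Suppose that one of these algorithms exists, and let $K$ be a closed connected combinatorial $6$-manifold. Compute its integral homology. If this differs from the homology of a sphere, then $K$ is not a PL sphere. Otherwise $K$ is a $\Z$-homology sphere, and we compute $h=h(\Delta_K)$ for $d=d_0$.

If $K$ is a PL sphere, then $h$ is the $h$-vector of a PL ball. Conversely, if $h$ is the $h$-vector of a simplicial ball, then $K$ is simply connected by Theorem~\ref{thm:universal} and Lemma~\ref{lem:pi1}. It is then a homotopy sphere, and hence a PL sphere by the PL Poincar\'e theorem in dimension $6$ (see \cite{RS}). So running the algorithm on $h$ decides whether $K$ is a PL sphere, contrary to Novikov's theorem.
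\end{proof}

Other choices of $K$ separate the classes of balls. Recall that polyhedral balls are shellable, shellable complexes are constructible, and links in a constructible complex are constructible; see \cite{BL2,Bjo}.

\begin{theorem}\label{thm:classes}
For every sufficiently large $d$, each of the following exists in dimension $d-1$:
\begin{enumerate}
\item a PL ball whose $h$-vector is not that of any constructible ball, and hence not that of any shellable or polyhedral ball;
\item a $\Z$-homology ball whose $h$-vector is not that of any simplicial ball;
\item a $\Z/2\Z$-homology ball whose $h$-vector is not that of any $\Z$-homology ball.
\end{enumerate}
\end{theorem}

\begin{proof}
In each case we take $\Delta_K$ for a suitable $K$. For (1), let $K$ be a nonconstructible PL $3$-sphere \cite{HZ}. If some $K\setminus F$ were constructible, then so would be $K=(K\setminus F)\cup\ov F$. For (2), let $K$ triangulate the Poincar\'e homology sphere, and use Lemma~\ref{lem:pi1}. For (3), let $K$ triangulate the lens space $L(3,1)$. Then $H_1(K\setminus F;\Z)=\Z/3\Z$, so $K\setminus F$ is not a link in a $\Z$-homology ball.
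\end{proof}

\begin{remark}
The necessary conditions of \cite{BL2,Kol,GMN} all hold for $\Z$-homology balls. By Theorem~\ref{thm:classes}(2), no collection of conditions with this property, effective or not, characterizes the $h$-vectors of simplicial balls in any sufficiently high dimension.
\end{remark}

The dimension of $\Delta_K$ grows very quickly with $K$, and we have made no attempt to reduce it. In particular, Theorem~\ref{thm:main} does not address any single dimension. Nor does Theorem~\ref{thm:classes} separate PL balls from simplicial balls. We close with these two questions.

\begin{question}
Is there a fixed dimension in which the set of $h$-vectors of simplicial balls is undecidable?
\end{question}

\begin{question}
Is the $h$-vector of every simplicial ball also the $h$-vector of a PL ball?
\end{question}

\end{document}
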